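# The Baire classes are pairwise non-isomorphic Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal B_\alpha$ be the Banach space of bounded functions of Baire class $\alpha$ on $[0,1]$. We prove that $\mathcal B_\alpha$ embeds isomorphically into $\mathcal B_\beta$ only if $\alpha\le\beta$. For countable $\beta$, we prove that $\mathcal B_\beta$ is a quotient of $\mathcal B_\alpha$ only if $\alpha=\beta$. This solves the isomorphism problem for the Baire classes, which goes back to the work of Bade and Dashiell in 1973–74. It follows that the Baire classes in the bidual of any separable Banach space containing $C[0,1]$ are pairwise non-isomorphic. We also show that no lifting for Lebesgue measure, even a merely linear one, has values of bounded Baire class. All proofs are in ZFC.

## 1. Introduction

For a Polish space $X$, let $\mathcal B_0(X)$ be the space of bounded continuous real functions on $X$. For $0<\alpha\le\omega_1$, let $\mathcal B_\alpha(X)$ consist of the pointwise limits of bounded sequences from $\bigcup_{\beta<\alpha}\mathcal B_\beta(X)$. These are Banach spaces under the supremum norm. We write $\mathcal B_\alpha=\mathcal B_\alpha([0,1])$. "Operator" means bounded linear operator.

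Argyros, Godefroy and Rosenthal [1] attach two such hierarchies to any separable Banach space $E$.

- The *intrinsic Baire classes* $E^{**}_\alpha$ are obtained from $E$ by iterating weak\* sequential limits in $E^{**}$.
- The *Baire classes* $E^{**}_{\mathcal B_\alpha}$ consist of the elements of $E^{**}$ that are of class $\alpha$ on the weak\* compact dual ball and satisfy the barycentric formula there.

One always has $E^{**}_\alpha\subset E^{**}_{\mathcal B_\alpha}$, and for $E=C[0,1]$ both spaces are $\mathcal B_\alpha$. Ludvík and Spurný [9] showed that the class of an individual element can often be read off from the extreme points of the dual ball. They also compared the two hierarchies for $L_1$-preduals. Pelczar-Barwacz, Silber and Wawrzycki [12] recently constructed spaces whose intrinsic hierarchy has any prescribed length at most $\omega$.

These results concern the position of the classes inside the bidual. We ask whether the Banach space structure of a class determines its level. For $E=C[0,1]$ this is the classical isomorphism problem for the Baire classes.

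### Previous results

Bade [2] proved that $\mathcal B_\beta$, in its natural position, is uncomplemented in $\mathcal B_\alpha$ for $\beta<\alpha$. Jayne [5] developed the isometric theory.

Dashiell [4] proved that, for countable $\beta$, the space $\mathcal B_\beta$ is not isomorphic to a complemented subspace of $C(S)$ for any σ-Stonian compact space $S$. In particular, it is not isomorphic to $\mathcal B_{\omega_1}$. He also distinguished $\mathcal B_1$ from the higher classes.

This left open whether $\mathcal B_\beta$ and $\mathcal B_\alpha$ can be isomorphic for $2\le\beta<\alpha<\omega_1$; see also the monograph [3]. To my knowledge, no such pair had been distinguished, not even $\mathcal B_2$ and $\mathcal B_3$.

### New results

**Theorem A.** *Let $X,Y$ be Polish spaces with $X$ uncountable, and let $0\le\beta<\alpha\le\omega_1$. Then $\mathcal B_\alpha(X)$ is not isomorphic to a subspace of $\mathcal B_\beta(Y)$.*

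**Theorem B.** *Let $\beta<\omega_1$ and $\alpha\le\omega_1$. Then $\mathcal B_\beta$ is isomorphic to a quotient of $\mathcal B_\alpha$ if and only if $\alpha=\beta$. Moreover, $\mathcal B_\beta$ is not isomorphic to a quotient of $C(S)$ for any σ-Stonian compact space $S$. In particular, it is not a quotient of $\ell_\infty$.*

Thus no space $\mathcal B_\alpha$, $\alpha\le\omega_1$, is isomorphic to a complemented subspace of a different one. Theorems A and B contain the results of Bade and Dashiell quoted above.

Both rest on a theorem about arbitrary operators. Let $K$ be compact metrizable and let $T:\mathcal B_\alpha(K)\to\mathcal B_\beta(Y)$ be an operator. Its *representing measures* $\mu_y\in M(K)=C(K)^*$ are defined by
$$
\int f\,d\mu_y=(Tf)(y)\qquad(f\in C(K),\ y\in Y).
$$
This formula need not hold for discontinuous $f$.

**Theorem C.** *Let $K$ be compact metrizable, let $Y$ be Polish, and let $\beta<\alpha\le\omega_1$. The representing measures of any operator $T:\mathcal B_\alpha(K)\to\mathcal B_\beta(Y)$ form a norm separable subset of $M(K)$.*

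For biduals we obtain the following.

**Corollary D.** *Let $E,F$ be separable Banach spaces such that $E$ contains an isomorphic copy of $C[0,1]$. If $\beta<\alpha\le\omega_1$, then $E^{**}_\alpha$ does not embed isomorphically into $F^{**}_{\mathcal B_\beta}$. Hence the intrinsic Baire classes of $E$ are pairwise non-isomorphic, and so are its Baire classes.*

*In particular, for a separable real $L_1$-predual $E$, either $E^{**}_1=E^{**}$, or each of the two hierarchies consists of pairwise non-isomorphic spaces.*

The last application concerns liftings. Under the continuum hypothesis, Lebesgue measure has a lifting with Borel values (von Neumann and Stone [11]). It is consistent that it has none (Shelah [15]). Every element of $L_\infty[0,1]$ has a representative in $\mathcal B_2$, so it is natural to ask whether a lifting can have bounded class. I recall this question being attributed to A. H. Stone, and I know of no earlier answer.

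**Corollary E.** *Let $1\le\beta<\omega_1$. No operator $L_\infty[0,1]\to\mathcal B_\beta$ selects a representative of each equivalence class. No Boolean lifting of the measure algebra, or of the category algebra, of $[0,1]$ has all its values in $\mathbf\Sigma^0_\beta$.*

The difficulty throughout is that operators need not respect pointwise limits. Section 3 shows that an operator fixing the continuous functions must nevertheless respect, at generic points, a suitably chosen transfinite system of countable unions. Sections 4 and 5 deduce the results above.

## 2. Preliminaries

Let $\Delta=\{0,1\}^{\mathbb N}$. A *Cantor set* is a homeomorphic copy of $\Delta$. We use the notation $\mathbf\Sigma^0_\xi,\mathbf\Pi^0_\xi,\mathbf\Delta^0_\xi$ for the Borel classes, and the following known facts.

**(F1)** For $\alpha<\omega_1$, a bounded function belongs to $\mathcal B_\alpha(X)$ if and only if it is $\mathbf\Sigma^0_{\alpha+1}$-measurable [6, §24]. The space $\mathcal B_{\omega_1}(X)$ consists of all bounded Borel functions. Each $\mathcal B_\alpha(X)$ is a Banach algebra. For $\alpha\ge1$ we have these standard consequences:

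- The space $\mathcal B_\alpha(X)$ is the closed linear span of the indicator functions it contains. (Use the reduction property [6, 22.16].)
- Extension by zero from a closed subset preserves the class $\alpha$.
- A bounded function belongs to $\mathcal B_\alpha(X)$ if it is constant on each member of a countable partition into sets whose indicators lie in $\mathcal B_\alpha(X)$.

**(F2)** For compact metrizable $K$, integration identifies $\mathcal B_\alpha(K)$ isometrically with $C(K)^{**}_\alpha$. If $L$ is also compact metrizable and $J:C(K)\to C(L)$ is an operator, then $J^{**}$ maps $\mathcal B_\alpha(K)$ into $\mathcal B_\alpha(L)$, and
$$(J^{**}f)(y)=\int f\,d(J^*\delta_y).$$
Both statements follow by induction from dominated convergence. In particular, Milutin's theorem $C[0,1]\cong C(\Delta)$ gives $\mathcal B_\alpha\cong\mathcal B_\alpha(\Delta)$.

**(F3)** *Let $K,P$ be compact metrizable, and let $U:C(K)\to C(P)$ be an operator whose adjoint has nonseparable range. Then there are operators $J:C(\Delta)\to C(K)$ and $V:C(P)\to C(\Delta)$ such that $VUJ$ is the identity.*

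This combines two theorems. By Rosenthal [14], an operator on $C(K)$ whose adjoint has nonseparable range is an isomorphism on some copy of $C(\Delta)$. By Pełczyński [13], every copy of $C(\Delta)$ in a separable Banach space contains a further copy that is complemented in the whole space.

Scalars are real. Theorems A and B also hold for complex scalars, since the complex space $\mathcal B_\alpha(X)$ is real-isomorphic to the real space $\mathcal B_\alpha(X\times\{0,1\})$.

## 3. Operators that fix the continuous functions

**Theorem 3.1.** *Let $\beta<\omega_1$. There is no operator $R:\mathcal B_{\beta+1}(\Delta)\to\mathcal B_\beta(\Delta)$ such that $Rf=f$ for all $f\in C(\Delta)$.*

Throughout this section, $\rho=\beta+1$.

### 3.1. A space of labelled trees

Define a tree $\mathsf T$ of finite sequences of natural numbers, with a rank function $r$, as follows. The root $\varnothing$ has rank $\rho$. A node of rank $0$ is a leaf. A node $t$ of positive rank is an *inner node* and has children $tn$, $n\in\mathbb N$. If $r(t)=\eta+1$, all its children have rank $\eta$. If $r(t)$ is a limit ordinal, the ranks $r(tn)$ increase strictly to $r(t)$. Thus
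$$
\eta<r(t)\quad\Longrightarrow\quad \{n:r(tn)<\eta\}\text{ is finite}.\tag{1}
$$

Let $I$ be the set of inner nodes and $\Lambda$ the set of leaves. Since $\Lambda$ is countably infinite, we identify $\Delta$ with $\{0,1\}^\Lambda$ in this section.

The *family* of $t\in I$ is the set $\{t\}\cup\{tn:n\in\mathbb N\}$. Put
$$
\Omega=\{b\in\{0,1\}^{\mathsf T}: b\text{ takes the value }1\text{ exactly once on each family}\}.
$$
This is a $G_\delta$ set in the product topology, hence a Polish space. Let $\pi:\Omega\to\Delta$ be restriction to the leaves.

Given $I'\subset I$ and a system $\mathbf M=(M_t)_{t\in I'}$ of infinite subsets of $\mathbb N$, define the closed set
$$
\Omega(\mathbf M)=\{b\in\Omega: b(tn)=0\text{ whenever }t\in I',\ n\notin M_t\}.
$$
The restriction imposed at a single node $t$ is also an open condition. Indeed, it says that $b(t)=1$ or that $b(tn)=1$ for some $n\in M_t$.

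The next lemma says that, however the sets $M_t$ are chosen, the label of the root remains hard to compute from the leaves. It is a category version of the rank arguments of Steel [17] and Miller [10]. The use of intermediate topologies is in the spirit of Solecki [16].

**Lemma 3.2.** *Let $\mathbf M=(M_t)_{t\in I}$ be a system of infinite sets, and let $G$ be comeagre in $\Omega(\mathbf M)$. There is no $A\in\mathbf\Sigma^0_\rho(\Delta)$ such that*
$$\pi(b)\in A\iff b(\varnothing)=1\qquad\text{for all }b\in G.$$

*Proof.* Write $Z=\Omega(\mathbf M)$. Unqualified topological terms refer to the product topology on $Z$. For a finite partial function $p$ from $\mathsf T$ to $\{0,1\}$, let $[p]$ be the set of its extensions in $Z$.

Call a node *allowed* if it is the root or has the form $tn$ with $n\in M_t$. Call two distinct nodes *adjacent* if they belong to a common family.

*Step 1. If $p^{-1}(1)$ consists of allowed, pairwise non-adjacent nodes, then $[p]\ne\emptyset$.*

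We define $b$ starting from the root. Let $b(\varnothing)=p(\varnothing)$ if this is defined, and $b(\varnothing)=0$ otherwise. Suppose $b(t)$ has been defined for an inner node $t$.

If $b(t)=1$, label all children of $t$ by $0$. If $b(t)=0$, label exactly one child by $1$. Take the child with $p$-value $1$ if there is one. Otherwise take an allowed child such that neither it nor any of its descendants lies in $\operatorname{dom}p$. Such a child exists because $M_t$ is infinite.

A node labelled $1$ either has $p$-value $1$, or lies outside $\operatorname{dom}p$ together with all its descendants. In both cases none of its children has $p$-value $1$. Hence $b\in[p]$.

For $1\le\xi\le\rho$, let $\tau_\xi$ be the topology on $Z$ generated by the coordinates $b(t)$ with $r(t)<\xi$.

*Step 2. If $1\le\eta<\rho$ and $F$ is $\tau_\eta$-closed, then the interior of $F$ in the product topology is $\tau_{\eta+1}$-open.*

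Let $b\in Z$ and suppose $[b|_S]\subset F$, where $S$ is finite. A node of rank greater than $\eta$ is adjacent to only finitely many nodes of rank less than $\eta$. This follows from (1), applied to the node and to its parent. Hence the set
$$
\begin{aligned}
S^+={}&\{s\in S:r(s)\le\eta\}\\
&\cup\{u:r(u)<\eta,\ u\text{ is adjacent to some }s\in S\text{ with }r(s)>\eta\}
\end{aligned}
$$
is finite, and $[b|_{S^+}]$ is a $\tau_{\eta+1}$-open neighbourhood of $b$. It suffices to show that this neighbourhood lies in $F$.

Let $b'\in[b|_{S^+}]$, and let $S'$ be a finite set of nodes of rank less than $\eta$. Since $S\cap S'\subset S^+$, the union $p=b|_S\cup b'|_{S'}$ is a function. It takes the value $1$ only at allowed nodes.

Suppose that $s\in S$ and $u\in S'$ are adjacent and $b(s)=b'(u)=1$. If $r(s)\le\eta$, then $s\in S^+$, so $b'(s)=b'(u)=1$. If $r(s)>\eta$, then $u\in S^+$, so $b(s)=b(u)=1$. Both are impossible.

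By Step 1, $[p]\neq\emptyset$. Thus every basic $\tau_\eta$-neighbourhood $[b'|_{S'}]$ of $b'$ meets $F$, and so $b'\in F$.

*Step 3. If $1\le\xi\le\rho$ and $A\in\mathbf\Sigma^0_\xi(\Delta)$, then $Z\cap\pi^{-1}(A)$ differs from a $\tau_\xi$-open set by a meagre set.*

This is clear for $\xi=1$. For $\xi>1$, write $A=\bigcup_nA_n$ with $A_n\in\mathbf\Pi^0_{\eta_n}$ and $1\le\eta_n<\xi$. By induction, $Z\cap\pi^{-1}(A_n)$ differs from a $\tau_{\eta_n}$-closed set $F_n$ by a meagre set. The set $F_n$ differs from its interior by a nowhere dense set, and that interior is $\tau_\xi$-open by Step 2. Now take the union over $n$.

*Step 4.* The set $W=\{b\in Z:b(\varnothing)=1\}$ is clopen, and it is nonempty by Step 1. If $A$ were as in the statement, Step 3 would give a $\tau_\rho$-open set $U$ with $U\triangle W$ meagre. By the Baire category theorem, $U$ is nonempty and the open set $U\setminus W$ is empty.

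However, $U$ contains a nonempty set $[p]$ with $\varnothing\notin\operatorname{dom}p$. By Step 1, $p$ has an extension $b\in Z$ with $b(\varnothing)=0$. This is a contradiction. ∎

### 3.2. Adapting the tree to an operator

Suppose that $R$ is an operator as in Theorem 3.1. For $b\in\Omega$ and $A\in\mathbf\Delta^0_{\rho+1}(\Delta)$, define the *defect*
$$
d_b(A)=(R1_A)(\pi b)-1_A(\pi b).
$$
Each $d_b$ is finitely additive, has total variation at most $\|R\|+1$, and vanishes on clopen sets. For fixed $A$, the function $b\mapsto d_b(A)$ is Borel.

Enumerate $I$ without repetitions as $\{t_\xi:\xi<\lambda\}$, where $\lambda<\omega_1$, so that the ranks are nondecreasing. A *system of length* $\xi\le\lambda$ is a system $\mathbf M=(M_t)$ of infinite subsets of $\mathbb N$, indexed by $\{t_\eta:\eta<\xi\}$.

Such a system determines sets $A_t\subset\Delta$. For a leaf $t$, let $A_t=\{x:x(t)=1\}$. For $t=t_\eta$ with $\eta<\xi$, define recursively
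$$
E_{t,n}=A_{tn}\setminus\bigcup_{m<n}A_{tm},
\qquad
A_t=\Delta\setminus\bigcup_{n\in M_t}E_{t,n}.
$$
Induction on the rank gives $E_{t,n}\in\mathbf\Delta^0_{r(t)}$ and $A_t\in\mathbf\Pi^0_{r(t)}$ for these inner nodes. It also gives
$$
1_{A_t}(\pi b)=b(t)\qquad(b\in\Omega(\mathbf M)).\tag{2}
$$
Indeed, if (2) holds for the children of $t$, then $1_{E_{t,n}}(\pi b)=b(tn)$, and $\sum_{n\in M_t}b(tn)=1-b(t)$.

Let $\mathcal C(\mathbf M)$ be the algebra generated by all the sets $A_t$ so defined. It is countable, contains the clopen sets, and lies in $\mathbf\Delta^0_{\rho+1}$.

A *stage of length* $\xi$ is a pair $(\mathbf M,G)$ such that $\mathbf M$ is a system of length $\xi$, the set $G$ is a dense $G_\delta$ subset of $\Omega(\mathbf M)$, and
$$
d_b(C)=0\qquad(b\in G,\ C\in\mathcal C(\mathbf M)).\tag{3}
$$
The empty system together with $G=\Omega$ is a stage of length $0$.

**Lemma 3.3.** *Let $\xi\le\zeta\le\lambda$, let $(\mathbf M,G)$ be a stage of length $\xi$, and let $F\subset G$ be finite. Then there is a stage $(\mathbf M',G')$ of length $\zeta$ such that $\mathbf M'$ extends $\mathbf M$ and $F\subset G'\subset G$.*

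*Proof.* We use induction on $\zeta$, simultaneously for all $\xi,\mathbf M,G,F$. The case $\xi=\zeta$ is trivial.

*Successor step.* By the induction hypothesis we may assume that $\zeta=\xi+1$. Let $t=t_\xi$. The pairwise disjoint sets $E_{t,n}$ are already determined and belong to $\mathcal C(\mathbf M)$. For $N\subset\mathbb N$, put
$$E_N=\bigcup_{n\in N}E_{t,n}\in\mathbf\Sigma^0_\rho.$$

As in Whitley's proof of Phillips' theorem [18], fix an uncountable family $\mathcal N$ of infinite subsets of $\mathbb N$ with pairwise finite intersections.

Let $b\in G$ and $C\in\mathcal C(\mathbf M)$. By (3), the number $d_b(C\cap E_N)$ does not change when $N$ is changed by a finite set. Finitely many members of $\mathcal N$ can be made disjoint by such changes. Therefore
$$
\sum_{N\in\mathcal N}|d_b(C\cap E_N)|\le\|R\|+1.\tag{4}
$$

For $k\ge1$ consider the Borel sets
$$
D(N,C,k)=\{b\in G:|d_b(C\cap E_N)|>1/k\}.
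$$
Fix $C$ and $k$. By (4), each point of $G$ lies in $D(N,C,k)$ for only finitely many $N\in\mathcal N$. It follows that $D(N,C,k)$ is nonmeagre in the Polish space $G$ for only countably many $N\in\mathcal N$. Otherwise, by the Baire property, the sets corresponding to some infinite sequence of distinct $N$ would be comeagre in the same nonempty basic open set. They would then have a common point.

There are only countably many pairs $(C,k)$. We can therefore choose $N\in\mathcal N$ such that all the sets $D(N,C,k)$ are meagre in $G$ and disjoint from $F$. Let $G_0$ be a dense $G_\delta$ subset of $G$ that misses all of them. Adding finitely many points to a $G_\delta$ set gives a $G_\delta$ set, so we may assume $F\subset G_0$.

Extend $\mathbf M$ to $\mathbf M'$ by setting
$$
M_t=N\cup\{n:b(tn)=1\text{ for some }b\in F\},
$$
and let $G'=G_0\cap\Omega(\mathbf M')$. Then $F\subset G'$. Since $\Omega(\mathbf M')$ is relatively open in $\Omega(\mathbf M)$, the set $G'$ is a dense $G_\delta$ in $\Omega(\mathbf M')$.

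The set $M_t\setminus N$ is finite. Hence $d_b(C\cap E_{M_t})=0$ for all $b\in G'$ and $C\in\mathcal C(\mathbf M)$. Every member of $\mathcal C(\mathbf M')$ has the form
$$(C_1\cap E_{M_t})\cup(C_2\setminus E_{M_t}),\qquad C_1,C_2\in\mathcal C(\mathbf M).$$
So (3) holds for $(\mathbf M',G')$.

*Limit step.* Choose $\xi=\zeta_0<\zeta_1<\cdots$ with supremum $\zeta$, and a base $(U_k)_{k\ge0}$ of $\Omega$. Start with $(\mathbf M_0,G_0,F_0)=(\mathbf M,G,F)$.

Suppose that $(\mathbf M_k,G_k)$ is a stage of length $\zeta_k$ and that $F_k\subset G_k$ is finite. If $U_k$ meets $\Omega(\mathbf M_k)$, form $F_{k+1}$ by adding to $F_k$ a point of $U_k\cap G_k$. Otherwise let $F_{k+1}=F_k$. The induction hypothesis gives a stage $(\mathbf M_{k+1},G_{k+1})$ of length $\zeta_{k+1}$ such that $\mathbf M_{k+1}$ extends $\mathbf M_k$ and
$$F_{k+1}\subset G_{k+1}\subset G_k.$$

Put $\mathbf M'=\bigcup_k\mathbf M_k$ and $G'=\bigcap_kG_k$. Then $G'$ is a $G_\delta$ subset of $\Omega(\mathbf M')=\bigcap_k\Omega(\mathbf M_k)$, and it contains every $F_k$. It therefore meets every $U_k$ that meets $\Omega(\mathbf M')$, so it is dense in $\Omega(\mathbf M')$. Finally, (3) holds because $\mathcal C(\mathbf M')=\bigcup_k\mathcal C(\mathbf M_k)$. ∎

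*Proof of Theorem 3.1.* If $R$ exists, Lemma 3.3 gives a stage $(\mathbf M,G)$ of length $\lambda$. By (3) and (2),
$$
(R1_{A_\varnothing})(\pi b)=1_{A_\varnothing}(\pi b)=b(\varnothing)\qquad(b\in G).
$$
Since $R1_{A_\varnothing}\in\mathcal B_\beta(\Delta)$, the set $A=\{R1_{A_\varnothing}>1/2\}$ belongs to $\mathbf\Sigma^0_{\beta+1}=\mathbf\Sigma^0_\rho$. This contradicts Lemma 3.2. ∎

## 4. Embeddings, biduals and liftings

**Lemma 4.1.** *Let $Y$ be Polish and $K$ compact metrizable. Let $(\mu_y)_{y\in Y}$ be a bounded family in $M(K)$ such that $y\mapsto\int f\,d\mu_y$ is Borel for each $f\in C(K)$. Suppose the family is not norm separable. Then there are $\varepsilon>0$ and a Cantor set $P\subset Y$ such that $y\mapsto\mu_y$ is weak\* continuous on $P$, and $\|\mu_y-\mu_z\|>\varepsilon$ for distinct $y,z\in P$.*

*Proof.* Give $Y$ a finer Polish topology in which $y\mapsto\mu_y$ is weak\* continuous [6, 13.11], and fix a complete metric for it. By nonseparability, there are $\varepsilon>0$ and an uncountable set $Y_0\subset Y$ such that every pair of distinct points of $Y_0$ lies in
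$$O=\{(y,z):\|\mu_y-\mu_z\|>\varepsilon\}.$$
After removing countably many points, we may assume that $Y_0$ has no isolated points. The set $O$ is open, because the norm is weak\* lower semicontinuous.

Consequently, every open set meeting $Y_0$ contains the closures of two arbitrarily small open sets $V_0,V_1$ that meet $Y_0$ and satisfy $\overline{V_0}\times\overline{V_1}\subset O$. These closures are disjoint. Iterating gives a Cantor scheme, and its limit set $P$ has the required properties. By compactness, the two topologies agree on $P$. ∎

*Proof of Theorem C.* Suppose the representing measures are not norm separable, and take $P$ from Lemma 4.1. Then $Uf=(Tf)|_P$ defines an operator $U:C(K)\to C(P)$. Its adjoint has nonseparable range, since $U^*\delta_y=\mu_y$ for $y\in P$.

Take $J$ and $V$ from (F3). By (F2), the formula
$$
Rf=V^{**}\big((TJ^{**}f)|_P\big)
$$
defines an operator $R:\mathcal B_{\beta+1}(\Delta)\to\mathcal B_\beta(\Delta)$. For continuous $f$ we have $Rf=VUJf=f$. This contradicts Theorem 3.1. ∎

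*Proof of Theorem A.* Let $T:\mathcal B_\alpha(X)\to\mathcal B_\beta(Y)$ be an operator. We show that $T$ is not bounded below.

For $D\in\mathbf\Delta^0_2(X)$ put $\nu_y(D)=(T1_D)(y)$. Each $\nu_y$ is finitely additive, with total variation at most $\|T\|$.

We construct Cantor sets $K_0\supset K_1\supset\cdots$ in $X$, starting with an arbitrary one. Given $K_i$, compose $T$ with extension by zero from $K_i$. This gives an operator $\mathcal B_\alpha(K_i)\to\mathcal B_\beta(Y)$. By Theorem C, its representing measures $\mu^i_y$ form a norm separable set. They are therefore all absolutely continuous with respect to one finite positive measure $\theta_i$ on $K_i$. Since $K_i$ contains uncountably many disjoint Cantor sets, we can choose a Cantor set $K_{i+1}\subset K_i$ with $\theta_i(K_{i+1})=0$.

Let $(U_{i,k})_k$ be a sequence of relatively clopen subsets of $K_i$ decreasing to $K_{i+1}$. For every $y\in Y$,
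$$
\nu_y(U_{i,k})=\mu_y^i(U_{i,k})\longrightarrow\mu^i_y(K_{i+1})=0.
$$
Hence $\nu_y(K_{i+1})=-\lim_k\nu_y(U_{i,k}\setminus K_{i+1})$.

For fixed $k$, the sets $U_{i,k}\setminus K_{i+1}\subset K_i\setminus K_{i+1}$ are pairwise disjoint. Thus
$$
\sum_{i=0}^{n-1}|\nu_y(K_{i+1})|
=\lim_k\sum_{i=0}^{n-1}|\nu_y(U_{i,k}\setminus K_{i+1})|\le\|T\|.
$$
The functions $f_n=1_{K_1}+\dots+1_{K_n}$ therefore satisfy $\|f_n\|=n$ and $\|Tf_n\|\le\|T\|$. ∎

*Proof of Corollary D.* Let $j:C[0,1]\to E$ be an isomorphic embedding. Then $j^{**}$ is a weak\* continuous isomorphic embedding, so it embeds $\mathcal B_\alpha=C[0,1]^{**}_\alpha$ into $E^{**}_\alpha$. On the other hand, restriction embeds $F^{**}_{\mathcal B_\beta}$ isometrically into $\mathcal B_\beta(Y)$, where $Y$ is the dual ball of $F$ with its weak\* topology. Theorem A gives the first assertion. The second follows by taking $F=E$ and using $E^{**}_\gamma\subset E^{**}_{\mathcal B_\gamma}$.

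If $E^*$ is separable, then $E^{**}_1=E^{**}$ by Goldstine's theorem. A separable real $L_1$-predual with nonseparable dual contains $C(\Delta)$, and hence $C[0,1]$, by a theorem of Lazar and Lindenstrauss [7]. This gives the last assertion. ∎

*Proof of Corollary E.* We prove a more general statement. Let $\mathcal I$ be a proper σ-ideal on $[0,1]$ containing the singletons. Then no operator $T:\mathcal B_{\beta+1}\to\mathcal B_\beta$ satisfies
$$\{Tf\ne f\}\in\mathcal I\qquad\text{for all }f\in C[0,1].$$
Indeed, applying this condition to a countable dense subset of $C[0,1]$ shows that $\mu_y=\delta_y$ for all $y$ outside a set in $\mathcal I$. So $\mu_y=\delta_y$ for uncountably many $y$, contrary to Theorem C.

A linear lifting $L_\infty\to\mathcal B_\beta$ would give such an operator by composition with the natural map $\mathcal B_{\beta+1}\to L_\infty$. A Boolean lifting gives a Boolean homomorphism $h$ on the Borel sets with $h(A)\triangle A\in\mathcal I$, where $\mathcal I$ is the null or the meagre ideal. If all its values were in $\mathbf\Sigma^0_\beta$, then $1_A\mapsto1_{h(A)}$ would extend to an operator $\mathcal B_{\omega_1}\to\mathcal B_\beta$. Its restriction to $\mathcal B_{\beta+1}$ would again be such an operator. ∎

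## 5. Quotients

We first show that every operator into a class of countable level is given by its representing measures, up to a separable error. No relation between $\alpha$ and $\beta$ is assumed.

**Theorem 5.1.** *Let $1\le\alpha\le\omega_1$, let $\beta<\omega_1$, and let $Y$ be Polish. Let $T:\mathcal B_\alpha(\Delta)\to\mathcal B_\beta(Y)$ be an operator with representing measures $\mu_y$. For every bounded sequence $(f_n)$ in $\mathcal B_\alpha(\Delta)$, the set*
$$
\Big\{\Big((Tf_n)(y)-\int f_n\,d\mu_y\Big)_{n}:y\in Y\Big\}
$$
*is norm separable in $\ell_\infty$.*

*Proof.* By (F1), choose sets $D_j$, $j\in\mathbb N$, whose indicators lie in $\mathcal B_\alpha(\Delta)$ and have all the $f_n$ in their closed linear span. Define
$$
\iota:\Delta\to\Delta\times\Delta,\qquad \iota(x)=\big(x,(1_{D_j}(x))_j\big).
$$
The set $\Gamma=\iota(\Delta)$ is the graph of a Borel map, so it is Borel. Let $L$ be its closure, and let $q:L\to\Delta$ be the first projection.

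By the Stone–Weierstrass theorem, $h\mapsto h\circ\iota$ maps $C(L)$ into $\mathcal B_\alpha(\Delta)$. It is an isometry, and its range contains every $1_{D_j}$. Thus $f_n=h_n\circ\iota$ for a bounded sequence $(h_n)$ in $C(L)$.

Define $m_y\in M(L)$ by $\int h\,dm_y=T(h\circ\iota)(y)$ for $h\in C(L)$. Let $\sigma_y$ be the restriction of $m_y$ to $L\setminus\Gamma$. The image measure $q_*m_y$ equals $\mu_y$, and $h_n-f_n\circ q$ vanishes on $\Gamma$. Therefore
$$
(Tf_n)(y)-\int f_n\,d\mu_y=\int(h_n-f_n\circ q)\,d\sigma_y.
$$
It suffices to prove that $\{\sigma_y:y\in Y\}$ is norm separable.

*Step 1. For each nonempty compact $F\subset L\setminus\Gamma$, the set $\{m_y|_F:y\in Y\}$ is norm separable.*

Fix a metric on the zero-dimensional space $L$. Partition $L\setminus F$ into countably many nonempty clopen subsets $W_j$ of $L$ with $\operatorname{diam}W_j\le\operatorname{dist}(W_j,F)$. Choose a point $z_j\in F$ nearest to $W_j$.

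Define $\varphi:L\to F$ to be the identity on $F$ and to take the value $z_j$ on $W_j$. It is locally constant off $F$, and it moves each point by at most twice its distance from $F$. So $\varphi$ is continuous. The clopen sets $L_k=L\setminus\bigcup_{j<k}W_j$ decrease to $F$.

Because $F$ misses $\Gamma$, the sets $\iota^{-1}(W_j)$ partition $\Delta$. Their indicators lie in $\mathcal B_\alpha(\Delta)$. By (F1), for *every* bounded function $f$ on $F$, the function
$$
J_kf=\big(1_{L_k}\cdot(f\circ\varphi)\big)\circ\iota=\sum_{j\ge k}f(z_j)1_{\iota^{-1}(W_j)}
$$
belongs to $\mathcal B_\alpha(\Delta)$.

In particular, $TJ_k$ is an operator from $\mathcal B_{\beta+1}(F)$ to $\mathcal B_\beta(Y)$. Its representing measures are $\varphi_*(m_y|_{L_k})$. By Theorem C, all these measures, as $y$ and $k$ vary, lie in one closed separable subspace of $M(F)$. Step 1 follows, since for each $y$
$$
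\|\varphi_*(m_y|_{L_k})-m_y|_F\|\le|m_y|(L_k\setminus F)\longrightarrow0.
$$

*Step 2. The set $\{\sigma_y:y\in Y\}$ is norm separable.*

For clopen $B\subset L$, the function $y\mapsto m_y(B)$ is Borel. So is $y\mapsto|m_y|(B)$, which is a supremum over the countably many finite clopen partitions of $B$. By the monotone class theorem, both functions are Borel for every Borel set $B$.

Suppose the measures $\sigma_y$ do not form a separable set. Lemma 4.1 gives $\varepsilon>0$ and a Cantor set $P\subset Y$ with $\|\sigma_y-\sigma_z\|>\varepsilon$ for distinct $y,z\in P$. Let $p$ be a nonatomic Borel probability measure on $P$, and put
$$\theta(B)=\int_P|\sigma_y|(B)\,dp(y).$$
This is a finite Borel measure carried by $L\setminus\Gamma$. Choose a nonempty compact set $F\subset L\setminus\Gamma$ with $\theta(L\setminus F)<\varepsilon/4$.

The set of $y\in P$ with $|\sigma_y|(L\setminus F)<\varepsilon/4$ has positive $p$-measure, so it is uncountable. For distinct $y,z$ in this set, $\|m_y|_F-m_z|_F\|>\varepsilon/2$. This contradicts Step 1. ∎

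*Proof of Theorem B.* By (F2) we may replace $[0,1]$ by $\Delta$. Let $e_n(y)=y(n)$ be the coordinate functions on $\Delta$.

Suppose that $T:\mathcal B_\alpha(\Delta)\to\mathcal B_\beta(\Delta)$ is a surjective operator with $\alpha\ne\beta$, and let $\mu_y$ be its representing measures. By the open mapping theorem, bounded sequences lift to bounded sequences. The case $\alpha=0<\beta$ is impossible because $\mathcal B_\beta(\Delta)$ is nonseparable.

*Case $\alpha>\beta$.* Choose a bounded sequence $(f_n)$ with $Tf_n=e_n$. By Theorem C, the sequences $(\int f_n\,d\mu_y)_n$, $y\in\Delta$, form a separable subset of $\ell_\infty$. By Theorem 5.1, so do the sequences $((Tf_n)(y))_n=y$. But $\{0,1\}^{\mathbb N}$ is not separable in $\ell_\infty$.

*Case $1\le\alpha<\beta$.* The Borel map $y\mapsto\mu_y$ is weak\* continuous on a dense $G_\delta$ set, and hence on some Cantor set $P\subset\Delta$.

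Let $\mathcal U\subset\Delta\times P$ be a $\mathbf\Sigma^0_\beta$ set whose sections $\mathcal U_z$, $z\in\Delta$, exhaust $\mathbf\Sigma^0_\beta(P)$ [6, 22.3]. Fix a homeomorphism $y\mapsto(c_n(y))_n$ of $P$ onto $\Delta^{\mathbb N}$, and put
$$
U_n=\{y\in P:(c_n(y),y)\in\mathcal U\}\in\mathbf\Sigma^0_\beta(P).
$$
By (F1), $1_{U_n}\in\mathcal B_\beta(\Delta)$. Choose a bounded sequence $(f_n)$ with $Tf_n=1_{U_n}$.

By (F2), the functions $g_n(y)=\int f_n\,d\mu_y$, $y\in P$, belong to $\mathcal B_\alpha(P)$. By Theorem 5.1, there is a sequence $(a^k)_{k\in\mathbb N}$ in $\ell_\infty$ such that every $y\in P$ satisfies, for some $k$,
$$
\sup_n|1_{U_n}(y)-g_n(y)-a^k_n|<\tfrac12.\tag{5}
$$

Now diagonalize. The sets
$$V_n=\{y\in P:g_n(y)+a^n_n<\tfrac12\}$$
belong to $\mathbf\Sigma^0_{\alpha+1}(P)\subset\mathbf\Sigma^0_\beta(P)$. Write $V_n=\mathcal U_{z_n}$, and take $y\in P$ with $c_n(y)=z_n$ for all $n$. Then $y\in U_n$ if and only if $y\in V_n$. Hence
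$$|1_{U_k}(y)-g_k(y)-a^k_k|\ge\tfrac12\qquad\text{for every }k,$$
which contradicts (5).

*Quotients of $C(S)$.* Let $S$ be σ-Stonian, that is, the Stone space of a σ-complete Boolean algebra. Suppose that $Q:C(S)\to\mathcal B_\beta(\Delta)$ is a surjective operator. Choose a bounded sequence $(w_n)$ with $Qw_n=e_n$.

The $w_n$ lie in the closed span of the indicators of countably many clopen sets. These indicators define a continuous map $\psi:S\to\Delta$. By Tietze's theorem, $w_n=u_n\circ\psi$ for a bounded sequence $(u_n)$ in $C(\Delta)$.

In $S$, the closure of a countable union of clopen sets is clopen. So the sets that differ from a clopen set by a meagre set form a σ-algebra. Consequently, for each bounded Borel function $f$ on $\Delta$, the function $f\circ\psi$ agrees off a meagre set with a unique function $Jf\in C(S)$. The map $J$ is linear and contractive, and $Ju_n=w_n$.

The representing measures of $QJ:\mathcal B_{\omega_1}(\Delta)\to\mathcal B_\beta(\Delta)$ satisfy $\int u_n\,d\mu_y=y(n)$ for all $n$ and $y$. They are therefore not norm separable, contrary to Theorem C. ∎

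**Remark.** The hypothesis $\beta<\omega_1$ in Theorem B cannot be removed in ZFC. Under the continuum hypothesis, every zero-dimensional compact $F$-space of weight at most $2^{\aleph_0}$ embeds in the Čech–Stone compactification of $\mathbb N$ (Louveau [8]). This applies to the Stone space of the Borel algebra of $[0,1]$. So $\mathcal B_{\omega_1}$ is then a quotient of $\ell_\infty$, and hence of every $\mathcal B_\alpha$ with $\alpha\ge1$.
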